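\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\FS}{\operatorname{FS}}
\newcommand{\SF}{\operatorname{SF}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\cN}{\mathcal N}

\title[Size and number of square-sum-free sets]{The size and number of\\square-sum-free sets of integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A set of positive integers is square-sum-free if none of its nonempty
finite subsets adds up to a square. Let $\SF(N)$ be the largest size of
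such a subset of $\{1,\ldots,N\}$, and let $\nu(N)$ be the number of
such subsets. In 1986 Erd\H{o}s asked for the size of $\SF(N)$ and
observed that $\SF(N)\gg N^{1/3}$. Nguyen and Vu proved
$\SF(N)\le N^{1/3}(\log N)^{O(1)}$. We prove $\SF(N)\asymp N^{1/3}$ and
$\log\nu(N)\asymp N^{1/3}$. We also raise the constant $2^{1/3}$ in
Erd\H{o}s's construction to $(529/144)^{1/3}$. The proofs lift the subset
sums to a lattice using a structure theorem of Conlon, Fox and Pham.
For the count we repeatedly extract a structured block, following
the work of Wang and Yang on admissible sets. The main new ingredient is a mean value
estimate for quadratic Weyl sums in which no logarithm is lost.
\end{abstract}
\maketitle

\section{Introduction}

Throughout, $[N]=\{1,\ldots,N\}$ and logarithms are natural. We put
$e(t)=\exp(2\pi it)$ and write $\|t\|$ for the distance from $t$ to
$\Z$. The divisor function is $\tau$, and Euler's function is $\varphi$.

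For a finite set $A$ of positive integers, let $\FS(A)$ be its set of
subset sums, with $0$ included. We call $A$ \emph{square-sum-free} if
$\FS(A)$ contains no positive square. Thus $\{2,3,5\}$ is
square-sum-free, while $\{2,3,6\}$ is not. The property passes to subsets.
Define
\[
\begin{split}
 \SF(N)&=\max\{|A|:A\subseteq[N]\text{ is square-sum-free}\},\\
 \nu(N)&=\#\{A\subseteq[N]:A\text{ is square-sum-free}\}.
\end{split}
\]

The symbols $O$, $\ll$, $\gg$ and $\asymp$ have their usual meanings.
Implied constants are absolute unless a subscript or the text allows a
dependence. In statements about subsets of $[N]$, we assume that $N$
exceeds an absolute constant.

Erd\H{o}s \cite{Erdos1989} posed the problem of estimating $\SF(N)$ in
1986. It is Problem~587 in \cite{Bloom}. If $p$ is prime and
$k(k+1)/2<p$, then $\{p,2p,\ldots,kp\}$ is square-sum-free, and hence
\begin{equation}\label{eq:erdos}
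 \SF(N)\ge(2^{1/3}-o(1))N^{1/3}.
\end{equation}
Erd\H{o}s expected this example to be close to the truth. Alon
\cite{Alon} proved $\SF(N)\ll N/\log N$. Lipkin \cite{Lipkin} obtained
the exponent $3/4+o(1)$, Alon and Freiman \cite{AF} obtained $2/3+o(1)$,
and S\'ark\"ozy \cite{Sarkozy} proved $\SF(N)\ll\sqrt{N\log N}$.
Building on the work of Szemer\'edi and Vu \cite{SV}, Nguyen and Vu
\cite{NV} determined the exponent by proving
\begin{equation}\label{eq:NV}
 \SF(N)\le N^{1/3}(\log N)^{O(1)}.
\end{equation}
This is the best published bound that we know. We also recall an
announcement by Conlon, Fox and Pham of a bound with $\log\log N$ in
place of $\log N$, but we have no reference for it and do not use it.
We determine the order of magnitude.

\begin{theorem}\label{thm:size}
We have $\SF(N)\asymp N^{1/3}$. Moreover,
\[
 \liminf_{N\to\infty}\frac{\SF(N)}{N^{1/3}}
 \ge\left(\frac{529}{144}\right)^{1/3}=1.54\ldots.
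\]
\end{theorem}

Since $2^{1/3}=1.25\ldots$, the example in \eqref{eq:erdos} is optimal
up to a constant factor but is not asymptotically optimal. We do not
prove that $\SF(N)/N^{1/3}$ has a limit.

Theorem~\ref{thm:size} alone gives only $\log\nu(N)\ll N^{1/3}\log N$.
This logarithm can also be removed.

\begin{theorem}\label{thm:count}
We have $\log\nu(N)\asymp N^{1/3}$.
\end{theorem}

No subset sum in Erd\H{o}s's example is a perfect power. Both orders of
magnitude therefore remain valid when all perfect powers are forbidden.

The analytic input to both theorems is the following statement about
fractional parts.

\begin{theorem}\label{thm:arc}
For every $0<\kappa\le1$ there is $M=M(\kappa)\ge2$ with the following
property. Let $H\ge1$, $Z\ge MH^2$ and $\beta\in\R$. Suppose that
\begin{equation}\label{eq:dioph}
 \max\{|q|/H,\ Z^2|q\beta-b|\}\ge MH
 \qquad\text{for all }(q,b)\in\Z^2\setminus\{(0,0)\}.
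\end{equation}
Then for every $\gamma\in\R$ there is an integer $z\in[Z,(1+\kappa)Z]$
with $\|\beta z^2-\gamma\|\le1/H$.
\end{theorem}

Weyl's method gives such a statement with $Z^\varepsilon$ in place of
$M$, and the estimate in \cite{NV} loses a power of $\log Z$. In our
application $M$ is comparable to a power of $|A|/N^{1/3}$, so it must be
constant.

Our counting scheme comes from Wang and Yang \cite{WY}, and our lifting
of subset sums resembles theirs. They study
sets in which a subset sum determines its number of summands. They
regard each sum, together with that number, as a point of $\Z^2$, and they
use a small reserve of elements to fill the gaps between the sums of
the others. To count the sets without a logarithmic loss, they extract a
structured block containing a fixed proportion of the elements and
repeat, so that the costs form a geometric series.

For square-sum-free sets the extra coordinate need not be the number
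of summands, although it is in the construction for
Theorem~\ref{thm:size}. We obtain the coordinates and the reserve from
a theorem of Conlon, Fox and Pham \cite{CFP}. The lifted sums then
contain all integer points of a convex body. As in \cite{NV}, the
difficult case is a planar body, and we treat it by Fourier analysis.
There the main term has size $Z$ and the error is a sum of about $H$ Weyl
sums, each typically of size $\sqrt Z$. The two are comparable when
$|A|\asymp N^{1/3}$.

The Weyl sum at $h\beta$ is large when $h$ divides the denominator $m$
of a good approximation to $\beta$. Bounding the number of such $h$ by
$\tau(m)$ loses logarithms. We instead remove one prime $p$ from $h$.
This makes the modulus $h/p$ small enough for a lattice point count,
and the price is only the number of small primes dividing $m$. When that
number is large, $m$ is rare, and we use a larger prime $p$. The
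successive ranges of primes are modelled on those of Matom\"aki and
Radziwi\l\l{} \cite{MR}. Sorting integers by their small prime factors
in divisor sums goes back to Erd\H{o}s \cite{Erdos1952}.

Section~\ref{sec:lift} constructs the convex body.
Section~\ref{sec:multiples} counts the exceptional $h$, and
Section~\ref{sec:arcs} deduces Theorem~\ref{thm:arc}.
Theorems~\ref{thm:size} and~\ref{thm:count} are proved in
Sections~\ref{sec:size} and~\ref{sec:count}.

\section{Subset sums with recorded coordinates}\label{sec:lift}

In this paper a \emph{body} is a compact convex subset of $\R^d$ that has
nonempty interior and is symmetric about the origin. If the integer
points of a body $K$ span $\R^d$, then
\begin{equation}\label{eq:lattice}
 |K\cap\Z^d|\asymp_d\vol K;
\end{equation}
see \cite[Chapter~3]{TV}.

For a progression $P=\{\sum_{i=1}^dn_iq_i:a_i\le n_i\le b_i\}$, where
the $q_i$ and $n_i$ are integers, let $tP$ be defined by the bounds
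$ta_i\le n_i\le tb_i$. A progression is \emph{proper} if the listed sums
are distinct. We use the following case of \cite[Theorem~1.5]{CFP}.

\begin{theorem}\label{thm:CFP}
There are absolute constants $0<c_0\le1$ and $d_0$ such that the
following holds. Let $A\subseteq[N]$ have $m$ elements, where $m$ is large
and $N\le m^5$, and let $m^{1/3}\le s\le m^{2/3}$. Then there are sets
$A'\subseteq\widehat A\subseteq A$ and a proper progression
$P\supseteq\widehat A\cup\{0\}$ of dimension $d\le d_0$ such that
$|A\setminus\widehat A|=O(s\log m)$, $|A'|\le s$, the progression $c_0sP$
is proper, and $\FS(A')$ contains a translate of $c_0sP$.
\end{theorem}

We need the position and shape of the progression, as well as its size.
The filling step below is the one used in \cite{CFP} to deduce their
Theorem~1.4, and it plays the part of \cite[Lemma~4.4]{WY}.

\begin{proposition}\label{prop:body}
There is an absolute constant $0<c<1$ with the following property.
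Let $A\subseteq[N]$ have $k\ge N^{1/4}$ elements. Then there are
$1\le d\le d_0$, a linear form $\psi$ on $\R^d$ with integer
coefficients, a body $K\subseteq\R^d$ and a point $x^*\in\R^d$ such that
\begin{enumerate}
\item[(i)] $K\cap\Z^d$ spans $\R^d$, and $|A\cap\psi(K\cap\Z^d)|\ge ck$;
\item[(ii)] $|\psi|\le N/c$ on $K$;
\item[(iii)] $x^*\in c^{-1}kK$ and
 $\psi((x^*+ckK)\cap\Z^d)\subseteq\FS(A)$;
\item[(iv)] $\psi$ is injective on $ckK\cap\Z^d$.
\end{enumerate}
Moreover, $V=\vol K$ satisfies
\begin{equation}\label{eq:volume}
 k\ll V\ll N/k^{d-1}.
\end{equation}
\end{proposition}

\begin{proof}
We first restate Theorem~\ref{thm:CFP} in coordinates. Put
$s=\lfloor\sqrt k\rfloor$, and apply the theorem to a set
$A_j\subseteq A$ with $|A_j|\ge3^{-10}k$. Let $\psi(x)=\sum_iq_ix_i$.
Since $0\in P$, every element of $\widehat A$ has a lift to an integer
point of $B=\prod_i[-w_i,w_i]$. Here $w_i+1$ is the number of terms of
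$P$ in the $i$th direction, and we omit directions with $w_i=0$. With
$c_1=c_0/4$, the form $\psi$ is injective on $c_1sB\cap\Z^d$, and a
translate of the image lies in $\FS(A')$. The centre of this translate
is a subset sum of $A'$, so it has a lift $u^*\in sB\cap\Z^d$. Thus
\begin{equation}\label{eq:reserve}
 \psi\bigl(u^*+(c_1sB\cap\Z^d)\bigr)\subseteq\FS(A').
\end{equation}
Let $X\subseteq B$ consist of one lift of each element of
$\widehat A\setminus A'$. Then $|X|\ge2|A_j|/3$.

We next arrange that no proper linear subspace contains half of $X$.
Start with $A_0=A$. If a proper subspace $W$ contains at least half of
$X$, put $A_{j+1}=\psi(X\cap W)$ and apply the theorem again. Note that
$|A_{j+1}|\ge|A_j|/3$. Let $\Phi_j$ be the number of integers that are
sums of at most $s$ distinct elements of $A_j$. Some coordinate direction
is not contained in $W$, and each line in that direction meets $W$ at
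most once. By \eqref{eq:reserve},
\[
 \Phi_{j+1}\le|sB\cap W\cap\Z^d|\le\frac{|sB\cap\Z^d|}{s}
 \ll\frac{|c_1sB\cap\Z^d|}{s}\le\frac{\Phi_j}{s}.
\]
Since $\Phi_0\le sN+1\ll s^9$, the process stops at some $j\le9$. We keep
the notation of the last step, so $|X|\gg k$.

We now define the body. Let $Y=\sum_{x\in X}[-x,x]$ be the sum of the
segments from $-x$ to $x$, and let $K_0=(Y+sB)/k$. Choose a basis of
$\R^d$ inside $K_0$ whose determinant has maximal absolute value. By
Cramer's rule, the dual forms $\ell_1,\ldots,\ell_d$ are bounded by $1$
on $K_0$. Also $\sum_i|\ell_i(x)|\le t$ implies $x\in tK_0$. Since
\[
 \sum_{x\in X}|\ell_i(x)|=\max_Y\ell_i\le k,
\]
at least two thirds of $X$ lies in $K=CK_0$, where $C=3dk/|X|\asymp1$.
These points span $\R^d$, which proves (i). On $Y$ we have
$|\psi|\le kN$. On $B$ we have $|\psi|\ll N$, by \eqref{eq:reserve} and
$\FS(A')\subseteq[0,sN]$. This proves (ii).

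To prove (iii), put $x^*=u^*+\frac12\sum_{x\in X}x$, which lies in $kK$.
An integer point $u$ of $x^*+(c_1/2)kK_0$ can be written as
\[
 u=u^*+\sum_{x\in X}t_xx+v,\qquad 0\le t_x\le1,\quad v\in(c_1/2)sB.
\]
If more than $d$ of the $t_x$ lie strictly between $0$ and $1$, a linear
dependence among the corresponding vectors lets us move one of them to
$0$ or $1$. We may therefore assume that at most $d$ do. Let $u'$ be the
sum of the $x$ with $t_x=1$. Then $u-u^*-u'$ is an integer point of
$(d+c_1s/2)B\subseteq c_1sB$. By \eqref{eq:reserve},
\[
 \psi(u)=\psi(u')+\psi(u-u')
 \in\FS(\widehat A\setminus A')+\FS(A')\subseteq\FS(A).
\]
Thus (i)--(iii) hold for some absolute $c$, and they persist when $c$
decreases.

We obtain (iv) by lowering the dimension. If $\psi$ is injective on
$(c/4)kK\cap\Z^d$, replace $c$ by $c/4$. Otherwise $\psi$ vanishes at a
primitive integer vector $v\in(c/2)kK$, and $d\ge2$ because $\psi\ne0$.
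Project $\Z^d$, $K$ and $x^*$ to $\R^d/\R v$, and identify the image of
$\Z^d$ with $\Z^{d-1}$. The form $\psi$ descends to the quotient, and (i)
and (ii) are preserved. The preimage of a lattice point in the image of
$x^*+(c/2)kK$ is a line meeting that set. This line contains integer
points spaced by $v$, so it contains one in $x^*+ckK$. Hence (iii) holds
in the quotient with $c/2$. Fewer than $d_0$ projections can occur.

Finally, (i) and \eqref{eq:lattice} give $V\gg k$. Properties (ii) and
(iv) give $k^dV\ll|ckK\cap\Z^d|\ll kN$.
\end{proof}

\section{Multiples with a good rational approximation}\label{sec:multiples}

\begin{lemma}\label{lem:primitive}
Let $\alpha\in\R$ and $U,\varepsilon>0$. The number of coprime pairs
$(n,a)$ with $1\le n\le U$ and $|n\alpha-a|\le\varepsilon$ is
$O(1+U\varepsilon)$.
\end{lemma}

\begin{proof}
Two distinct such pairs are linearly independent. If there are at least
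two, apply \eqref{eq:lattice} to the body $|n|\le U$,
$|n\alpha-a|\le\varepsilon$, whose area is $4U\varepsilon$.
\end{proof}

We use two classical estimates, valid for $P\ge2$ and $2\le Q\le H$:
\begin{align}
 \#\{h\le H:h\text{ has no prime factor in }(P,Q]\}
 &\ll H\frac{\log P}{\log Q},\label{eq:sieve}\\
 \#\{h\le H:h\text{ has no prime factor above }P\}
 &\ll H\exp\left(-\frac{\log H}{2\log P}\right).\label{eq:smooth}
\end{align}
See \cite[Theorem~2.2]{HR} and \cite[Theorem~III.5.1]{Tenenbaum}.

In the next proposition, any exponent greater than $1/4$ would serve in
place of $2/7$. What matters is that the first term contains no
unbounded factor depending on $H$.

\begin{proposition}\label{prop:multiples}
Fix $\eta>0$. Let $\beta\in\R$, $H,R\ge1$ and $\varepsilon>0$, and suppose
that $y=(R\varepsilon)^{-1}\ge1$. Let $\mathcal B$ be the set of positive
integers $h\le H$ for which there are integers $r,a$ with
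\[
 1\le r\le R,\qquad\gcd(a,hr)=1,\qquad|hr\beta-a|\le\varepsilon.
\]
Then $|\mathcal B|\ll_\eta Hy^{-2/7}+(HR)^\eta$.
\end{proposition}

\begin{proof}
All constants in this proof may depend on $\eta$. Since
$|\mathcal B|\le H$, we may assume that $H$ and $y$ are large and that
$H>(HR)^\eta$. In particular, $\log(HR)\ll\log H$.

Call a coprime pair $(m,a)$ \emph{close} if $1\le m\le HR$ and
$|m\beta-a|\le\varepsilon$. For each $h\in\mathcal B$, fix a close pair
$(m_h,a_h)$ with $h\mid m_h$. For every positive integer $D$,
Lemma~\ref{lem:primitive} with $\alpha=D\beta$ gives
\begin{equation}\label{eq:close}
 \#\{(m,a)\text{ close}:D\mid m\}\ll1+\frac{H}{yD}.
\end{equation}

We first dispose of large $y$ by a divisor inequality of van der Corput
and Landreau \cite{Landreau}, which is also used in \cite{NV}. Put
$j=\lceil2/\eta\rceil$ and $X=(HR)^{1/j}$. An integer $m\le HR$ has fewer
than $j$ prime factors above $X$, counted with multiplicity. Merge its
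other prime factors, two factors at a time, for as long as the product
is at most $X$. Any two of the resulting factors have product above $X$,
so there are fewer than $2j$ of them. Hence
$\tau(m)\le2^j\sum_{D\mid m,\,D\le X}\tau(D)^{2j}$. By \eqref{eq:close},
\[
 |\mathcal B|\le\sum_{(m,a)\text{ close}}\tau(m)
 \ll\sum_{D\le X}\tau(D)^{2j}\left(1+\frac H{yD}\right)
 \ll X^2+\frac Hy(\log H)^C
\]
for some $C=C(\eta)$. This suffices when $y\ge(\log H)^{2C}$. We assume
from now on that $y<(\log H)^{2C}$.

We define a sequence of ranges of primes. Put $L_1=y^{3/10}$ and
$L_{i+1}=L_i^3$. Let $n\ge0$ be the number of indices $i$ with
$L_i\le(\log H)^{9/10}$. For $1\le i\le n$, set
\[
 Q_i=\exp(L_i),\qquad J_i=\lceil L_i^{1/20}\rceil,\qquad
 P_{i+1}=Q_i^{2J_i}.
\]
Also set $P_1=y$, $Q_{n+1}=H$ and $J_{n+1}=\lceil2\log(HR)\rceil$.
Then $y\le Q_i\le H$ for every $i\le n+1$.

We discard the $h$ with an unusual factorization. Remove from
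$\mathcal B$ all $h\le H/y$, and all $h$ that have no prime factor in
$(P_i,Q_i]$ for some $i\le n+1$. By \eqref{eq:sieve}, the indices $i\le n$
remove
\[
 \ll H\frac{\log y}{L_1}+H\sum_{i=1}^{n-1}\frac{J_iL_i}{L_{i+1}}
 \ll Hy^{-2/7}
\]
integers. Whether or not $n=0$, we have
$\log P_{n+1}\ll(\log H)^{19/20}$. By \eqref{eq:smooth} and
$y<(\log H)^{2C}$, the index $n+1$ removes $O(H/y)$ integers.

We divide the remaining $h$ into classes. Put $h$ in $\mathcal B_i$ if
$i$ is the least index for which $m_h$ has at most $J_i$ distinct prime
factors up to $Q_i$. Such an index exists, since $i=n+1$ has this
property. For $h\in\mathcal B_i$, choose a prime $p\mid h$ in $(P_i,Q_i]$,
and associate with $h$ the triple $(h',m_h,a_h)$, where $h'=h/p$. Given
the triple, there are at most $J_i$ choices for $p$, because $p\mid m_h$.
Thus $|\mathcal B_i|$ is at most $J_i$ times the number of triples. We
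have $h'\mid m_h$, and $h'$ lies in
\[
 \mathcal H_i=\Z\cap[H/Q_i^2,\ H/P_i].
\]
For every positive integer $t$,
\begin{equation}\label{eq:harmonic}
 \sum_{h'\in\mathcal H_i,\ t\mid h'}\frac1{h'}\ll\frac{\log Q_i}{t}.
\end{equation}

For the first class, \eqref{eq:close} and \eqref{eq:harmonic} give
\[
 |\mathcal B_1|\ll J_1\sum_{h'\in\mathcal H_1}\left(1+\frac H{yh'}\right)
 \ll\frac Hy\,J_1\log Q_1.
\]
If $n\ge1$, then $J_1\log Q_1\ll L_1^2\le y^{2/3}$. If $n=0$, then
$y>(\log H)^3$, and $J_1\log Q_1\ll(\log H)^2\le y^{2/3}$. In both cases
$|\mathcal B_1|\ll Hy^{-1/3}$.

For the later classes we use the many small prime factors of $m_h$.
Let $1\le i\le n$ and $h\in\mathcal B_{i+1}$. By the minimality of the
index, $m_h$ is divisible by a product $D$ of $J_i$ distinct primes up to
$Q_i$. There are at most $Q_i^{J_i}$ such products. For each of them,
\eqref{eq:harmonic} gives
\[
 \sum_{h'\in\mathcal H_{i+1}}\frac1{\lcm(h',D)}
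 \le\frac1D\sum_{t\mid D}t\sum_{h'\in\mathcal H_{i+1},\ t\mid h'}\frac1{h'}
 \ll\frac{2^{J_i}\log Q_{i+1}}D.
\]
Apply \eqref{eq:close} with modulus $\lcm(h',D)$, and sum over $h'$ and
$D$. The number of triples is
\[
 \ll\frac{HQ_i^{J_i}}{P_{i+1}}
 +\frac{H\log Q_{i+1}}{J_i!}\Biggl(\sum_{p\le Q_i}\frac2p\Biggr)^{J_i}
 \ll H\exp(-J_i)\log Q_{i+1}.
\]
Here we used $J!\ge(J/3)^J$ and Mertens's estimate
$\sum_{p\le Q_i}1/p=\log L_i+O(1)$, which is $o(J_i)$ as $y\to\infty$.
We also have $J_{i+1}\log Q_{i+1}\ll L_i^7$. This is clear for $i<n$,
and for $i=n$ it follows from $L_n^3>(\log H)^{9/10}$. Therefore
\[
 |\mathcal B_{i+1}|\ll HL_i^7\exp(-L_i^{1/20})\ll H/L_i.
\]
The sum of these bounds is $O(H/L_1)=O(Hy^{-3/10})$, which completes the
proof.
\end{proof}

\section{Squares in short arcs}\label{sec:arcs}

To prove Theorem~\ref{thm:arc}, we compare the number of solutions with a
local model attached to one rational approximation of $\beta$. The model
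is bounded below using the case $r=2$ of Burgess's theorem
\cite{Burgess}, which holds for every modulus.

\begin{theorem}\label{thm:Burgess}
Let $\chi$ be a nonprincipal Dirichlet character modulo $m$, and let $J$
be a real interval of length $|J|\ge1$. For every $\varepsilon>0$,
\[
 \sum_{t\in J\cap\Z}\chi(t)\ll_\varepsilon|J|^{1/2}m^{3/16+\varepsilon}.
\]
\end{theorem}

\begin{lemma}\label{lem:roots}
There is an absolute constant $C_0$ with the following property. Let
$q\ge1$ and $\gcd(b,q)=1$, and put
$\rho(s)=\#\{x\bmod q:bx^2\equiv s\pmod q\}$. Every real interval $J$
with $|J|\ge C_0\sqrt q$ satisfies $\sum_{s\in J\cap\Z}\rho(s)\gg|J|$.
\end{lemma}

\begin{proof}
The sum of $\rho$ over a period is $q$, so bounded $q$ are covered by
enlarging $C_0$. By subdividing $J$, it is enough to treat large $q$ and
$|J|=\sqrt q$. Write the odd part of $q$ as $uv^2$ with $u$ squarefree.
Replacing $b$ by $b+q$ if necessary, we may assume that $b$ is odd.

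We sort the roots $x$ according to $d=\gcd(x,v)$. For $d\mid v$, let
\[
 \sigma_d(t)=\mathbf1_{bt\equiv1\ (8)}\,\mathbf1_{\gcd(t,v/d)=1}
 \prod_{p\mid uv/d}\left(1+\left(\frac{bt}p\right)\right).
\]
The congruence $by^2\equiv t\pmod{q/d^2}$ has at least $\sigma_d(t)$
solutions with $\gcd(y,v/d)=1$. Indeed, suppose $\sigma_d(t)>0$. There is
a solution modulo every power of $2$. An odd prime $p\mid q/d^2$ either
divides $v/d$, and then $p\nmid t$, or divides $q/d^2$ exactly once. In
both cases its local factor is $1+(bt/p)$. Each solution $y$ lifts to $d$
residues $y'$ modulo $q/d$. The residues $x=dy'$ modulo $q$ satisfy
$bx^2\equiv d^2t$ and $\gcd(x,v)=d$. Hence
\begin{equation}\label{eq:roots}
 \sum_{s\in J\cap\Z}\rho(s)\ge
 \sum_{d\mid v,\ d\le q^{1/8}}d\sum_{t\in d^{-2}J\cap\Z}\sigma_d(t).
\end{equation}

We evaluate the inner sums with characters. Expand the product in
$\sigma_d$, and detect the condition modulo $8$ by the four characters
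modulo $8$. This expresses $\sigma_d$ as a combination of
$O_\varepsilon(q^\varepsilon)$ characters to moduli at most $8q$, with
coefficients $\pm1/4$. Exactly one term is principal, namely
$\frac14\mathbf1_{\gcd(t,2v/d)=1}$. Theorem~\ref{thm:Burgess} gives
\[
 d\sum_{t\in d^{-2}J\cap\Z}\sigma_d(t)
 =\frac{|J|\varphi(v/d)}{8v}+O_\varepsilon(q^{7/16+2\varepsilon}).
\]
We have $\sum_{d\mid v}\varphi(v/d)/v=1$, and the terms with $d>q^{1/8}$
contribute at most $\tau(v)q^{-1/8}$ to this sum. Thus the right side of
\eqref{eq:roots} is $(1/8+o(1))|J|$.
\end{proof}

For the rest of this section, constants may depend on $\kappa$. Fix a
smooth function $w:\R\to[0,1]$ that is supported on $[1,1+\kappa]$ and
equals $1$ on $[1+\kappa/3,1+2\kappa/3]$. For $Z\ge2$, $\alpha\in\R$ and a
reduced fraction $a/r$ with $r\ge1$, define
\begin{gather*}
 W(\alpha)=\sum_{z\in\Z}w(z/Z)e(\alpha z^2),\qquad
 \Delta(\alpha;a/r)=\max\{r,\ Z^2|r\alpha-a|\},\\
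 W(\alpha;a/r)=\frac1r\sum_{y\bmod r}e(ay^2/r)
 \int_\R w(x/Z)\,e\bigl((\alpha-a/r)x^2\bigr)\,dx.
\end{gather*}
The last expression is unchanged if $a/r$ is not written in lowest terms.
The following approximation is standard.

\begin{lemma}\label{lem:poisson}
We have $W(\alpha;a/r)\ll Z\Delta(\alpha;a/r)^{-1/2}$. If
$\Delta(\alpha;a/r)\le Z$, then $W(\alpha)=W(\alpha;a/r)+O(\sqrt Z)$.
\end{lemma}

\begin{proof}
Put $\xi=\alpha-a/r$ and $X=Z/r$. Poisson summation in each class modulo
$r$ gives $W(\alpha)=X\sum_{m\in\Z}G_mI_m$, where
\[
 G_m=\sum_{y\bmod r}e\left(\frac{ay^2+my}r\right),\qquad
 I_m=\int_\R w(u)e(Z^2\xi u^2-mXu)\,du.
\]
The term $m=0$ is $W(\alpha;a/r)$. The Gauss sums satisfy
$|G_m|\le\sqrt{2r}$, and the second derivative test gives
$I_m\ll\min\{1,(Z^2|\xi|)^{-1/2}\}$. This proves the first assertion.

We bound the other terms when $\Delta(\alpha;a/r)\le Z$. Then $X\ge1$ and
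$Z^2|\xi|\le X$. For $|m|\ge8$, the phase in $I_m$ has first derivative at
least $|m|X/2$ and second derivative at most $2X$ in absolute value. Two
integrations by parts give $I_m\ll(mX)^{-2}$. For $1\le|m|<8$ we have
$I_m\ll X^{-1/2}$, by the second derivative test if $Z^2|\xi|\ge X/8$ and
by the first derivative test otherwise. The terms with $m\ne0$ therefore
contribute $O(\sqrt{Xr})=O(\sqrt Z)$.
\end{proof}

Given $\beta\in\R$ and $H\ge1$, put
$\cN(m,a)=\max\{|m|/H,\ Z^2|m\beta-a|\}$. Let $(q,b)$ be a nonzero integer
vector minimizing $\cN$, and let $\Lambda=\cN(q,b)$. Dirichlet's theorem
gives $\Lambda\le Z<Z^2$, so $q\ne0$, and we take $q\ge1$. Minimality
gives $\gcd(b,q)=1$. For $h\in\Z$, define
\[
 E_h=W(h\beta)-W(h\beta;hb/q).
\]

\begin{proposition}\label{prop:mean}
For every $T\ge H$,
\[
 \sum_{1\le h\le T}|E_h|\ll T\sqrt Z
 \left(1+\frac{(TZ)^{1/10}}{\sqrt H}\right).
\]
\end{proposition}

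\begin{proof}
We first attach a rational approximation to each large term. If
$\Delta(h\beta;hb/q)\le Z$, with $hb/q$ taken in lowest terms, then
$E_h\ll\sqrt Z$ by Lemma~\ref{lem:poisson}. Consider any other $h$. Then
$W(h\beta;hb/q)\ll\sqrt Z$. Dirichlet's theorem gives a reduced fraction
$a/r$ with $\Delta(h\beta;a/r)\le Z$, and necessarily $a/r\ne hb/q$.
Choose $\lambda\in\{1,2,4,\ldots\}$ with
\[
 Z/(4\lambda^2)<\Delta(h\beta;a/r)\le Z/\lambda^2.
\]
Lemma~\ref{lem:poisson} gives $E_h\ll\lambda\sqrt Z$. Put $g=\gcd(a,h)$,
$h_1=h/g$ and $a_1=a/g$. Then
\begin{equation}\label{eq:reduced}
 h_1\le\frac Tg,\qquad r\le\frac Z{\lambda^2},\qquad\gcd(a_1,h_1r)=1,
 \qquad|h_1r\beta-a_1|\le\frac1{gZ\lambda^2}.
\end{equation}

We restrict $g$ and $\lambda$ using the minimality of $(q,b)$. Put
$m=h_1r$. Since $a_1/m\ne b/q$,
\[
 1\le|m(b-q\beta)+q(m\beta-a_1)|
 \le\frac{2H\Lambda\,\cN(m,a_1)}{Z^2}\le\frac{2H\,\cN(m,a_1)^2}{Z^2}.
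\]
On the other hand, \eqref{eq:reduced} and $T\ge H$ give
$\cN(m,a_1)\le TZ/(Hg\lambda^2)$. Hence $g\lambda^2\le2T/\sqrt H$.

For fixed $g$ and $\lambda$, apply Proposition~\ref{prop:multiples} to
\eqref{eq:reduced} with $\eta=1/10$. Its parameter $y$ equals
$g\lambda^4$, so the number of possible $h$ is
$O(Tg^{-9/7}\lambda^{-8/7}+(TZ)^{1/10})$. These $h$ contribute in total
\[
 \ll\sqrt Z\sum_{\lambda=1,2,4,\ldots}\lambda
 \left(T\lambda^{-8/7}+\frac{T(TZ)^{1/10}}{\lambda^2\sqrt H}\right).
\]
Both series converge, and the assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arc}]
We compare a smoothed count with its local model. Fix a smooth function
$f:\R\to[0,1]$ that is supported on $[-1,1]$ and equals $1$ on
$[-1/2,1/2]$. Put
\[
 F(t)=\sum_{n\in\Z}f\bigl(H(t-\gamma+n)\bigr)
 =\frac1H\sum_{h\in\Z}\widehat f(h/H)\,e\bigl(h(t-\gamma)\bigr).
\]
With $(q,b)$ as above and $\xi=\beta-b/q$, define
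\[
 S=\sum_{z\in\Z}w(z/Z)F(\beta z^2),\qquad
 S_0=\frac1q\sum_{y\bmod q}\int_\R w(x/Z)F(by^2/q+\xi x^2)\,dx.
\]
It suffices to prove $S>0$. The Fourier expansion gives
\[
 H(S-S_0)=\sum_{h\in\Z}\widehat f(h/H)\,e(-h\gamma)\,E_h.
\]
Here $E_0\ll1$, $|E_{-h}|=|E_h|$ and $\widehat f(t)\ll(1+|t|)^{-3}$.
Applying Proposition~\ref{prop:mean} with $T=H,2H,4H,\ldots$ and using
$H^2\le Z/M$, we obtain
\begin{equation}\label{eq:error}
 H|S-S_0|\ll H\sqrt Z+(HZ)^{3/5}\ll ZM^{-1/2}+Z^{9/10}.
\end{equation}

We now bound the model from below. Let
$\mathcal X=[(1+\kappa/3)Z,(1+2\kappa/3)Z]$ and $t(x)=q(\gamma-\xi x^2)$.
With $\rho$ as in Lemma~\ref{lem:roots},
\[
 S_0\ge\frac1q\int_{\mathcal X}\ \sum_{|s-t(x)|\le q/(2H)}\rho(s)\,dx.
\]
By \eqref{eq:dioph}, $q\le\Lambda H\le\Lambda^2/M$, so
$\Lambda\ge\sqrt{Mq}$. For large $M$, Lemma~\ref{lem:roots} therefore
applies to intervals of length $\asymp\Lambda$. If $\Lambda=q/H$, the inner
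sum is $\gg q/H$ for every $x$, and $S_0\gg Z/H$. Otherwise
$\Lambda=qZ^2|\xi|$. Then $|t'(x)|\asymp\Lambda/Z$ on $\mathcal X$, and
$J=t(\mathcal X)$ is an interval of length $\asymp\Lambda$. Changing
variables gives
\[
 S_0\gg\frac Z{q\Lambda}\int_{|u|\le q/(2H)}\ \sum_{s\in(J+u)\cap\Z}\rho(s)\,du
 \gg\frac ZH.
\]
In both cases the implied constant is independent of $M$. Since $Z\ge M$,
\eqref{eq:error} shows that $S>0$ when $M$ is large enough.
\end{proof}

\section{The order of magnitude}\label{sec:size}

\begin{proposition}\label{prop:small}
Let $A\subseteq[N]$ be square-sum-free, with $k\ge N^{1/4}$ elements. Then
the body in Proposition~\ref{prop:body} has volume $V\ll N/k^2$.
\end{proposition}

\begin{proof}
For $d\ge3$ this follows from \eqref{eq:volume}, so let $d\le2$. After a
unimodular change of coordinates, $\psi(x)=gx_1$ for a positive integer
$g$. Put $L=kK$ and $T_1=\max_{x\in L}x_1$, and let $T$ be the first
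coordinate of $x^*$.

We first show that
\begin{equation}\label{eq:T}
 T\asymp T_1,\qquad gT\ll kN.
\end{equation}
By (iii), $|T|\le T_1/c$, and by (ii), $gT_1\ll kN$. For the lower bound on
$T$, choose $v\in L$ with $v_1=T_1$. Since $K$ contains $d\le2$ independent
integer points, the translates of $K$ by $\Z^d$ cover $\R^d$. There is
thus an integer point $u$ in $x^*-(c/2)v+K\subseteq x^*+cL$. Subset sums
are nonnegative, so (iii) gives $0\le u_1\le T-cT_1/2+T_1/k$. This proves
\eqref{eq:T}.

We look for a square on the ray through $x^*$. Define $\kappa>0$ by
$(1+\kappa)^2=1+c^2/2$, and put $Z=\sqrt{T/g}$. If $z\in[Z,(1+\kappa)Z]$ is
an integer and $n=gz^2$, then $T\le n\le(1+c^2/2)T$. Hence
\begin{equation}\label{eq:ray}
 (n/T)x^*\in x^*+(c/2)L,\qquad gn=(gz)^2.
\end{equation}

Suppose $d=1$. Then $(n/T)x^*=n$ is an integer point, and (iii) would put
$(gz)^2$ in $\FS(A)$. So no such $z$ exists, which forces $Z<1/\kappa$ and
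$T\ll g$. Since $T\asymp kV$, we get $k^2V^2\ll gT\ll kN$. Together with
$V\gg k$, this gives $V\ll N/k^2$.

Suppose $d=2$. Write $x^*=(T,\alpha T)$, and put
\[
 \delta=\max\{t:(0,t)\in L\},\qquad H=\frac2{c\delta},\qquad\beta=g\alpha.
\]
Property (iv) gives $(0,1)\notin cL$, so $H>2$. The longest vertical chord
of $L$ passes through the origin, and therefore
\begin{equation}\label{eq:area}
 k^2V=\vol L\asymp T_1\delta\asymp T/H.
\end{equation}
Suppose that an integer $z\in[Z,(1+\kappa)Z]$ satisfies
$|\beta z^2-a|\le1/H$ for some integer $a$. With $n=gz^2$, equation
\eqref{eq:ray} gives
\[
 (n,a)=(n/T)x^*+(0,a-\beta z^2)\in x^*+cL.
\]
Again (iii) puts $(gz)^2$ in $\FS(A)$. Thus the conclusion of
Theorem~\ref{thm:arc} fails for $\gamma=0$.

We check that its hypotheses hold if $\mu=k^2V/N$ is large. Equations
\eqref{eq:T} and \eqref{eq:area} give $g\mu NH\ll kN$, that is,
\begin{equation}\label{eq:kg}
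 k/g\gg\mu H.
\end{equation}
Using \eqref{eq:area} and $V\gg k$, we deduce
\[
 Z^2=T/g\gg k^3H/g\ge(k/g)^3H\gg\mu^3H^4.
\]
Next, let $(q,b)$ be a nonzero integer vector. The form
$\ell(x)=gqx_2-bx_1$ is nonzero at some integer point of $K$, by (i), so
$\max_L|\ell|\ge k$. For $x\in L$, the point
$(0,x_2-\alpha x_1)=x-(x_1/T)x^*$ lies in a bounded dilate of $L$. Hence
$|x_2-\alpha x_1|\ll1/H$. Writing
$\ell(x)=gq(x_2-\alpha x_1)+(q\beta-b)x_1$ and using $T=gZ^2$, we obtain
\[
 |q|/H+Z^2|q\beta-b|\gg k/g\gg\mu H.
\]
All constants here, and $\kappa$, are absolute. If $\mu$ exceeded a
suitable absolute constant, Theorem~\ref{thm:arc} would therefore apply.
We conclude that $\mu\ll1$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:size}]
Let $A\subseteq[N]$ be square-sum-free, with $k\ge N^{1/4}$ elements.
Equation~\eqref{eq:volume} and Proposition~\ref{prop:small} give
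$k\ll V\ll N/k^2$. Hence $k\ll N^{1/3}$.
\end{proof}

The construction below refines the example $\{p,p+p^2,p+2p^2,\ldots\}$,
which we recall being credited to Cilleruelo. In both sets, a square
subset sum would have its number of summands divisible by $p$.

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:size}]
Let $p$ be the largest prime with $144\cdot23\,p^3\le N$, and put
\[
 A=\{p(144py-1):1\le y\le23p-1\}\subseteq[N].
\]
A sum of $j\ge1$ distinct elements of $A$ has the form $p(144pY-j)$, with
$Y$ an integer and $j<23p$. If it is a square, then $j=pi$ with
$1\le i\le22$, and $144Y-i$ is a square. The squares modulo $16$ are
$0,1,4,9$, so $i\in\{7,12,15,16\}$. For these values, $-i$ is congruent to
$2,6,3,2$ modulo $9$, and none of these is a square modulo $9$. Hence $A$
is square-sum-free. By the prime number theorem,
$|A|^3/N\to23^2/144$.
\end{proof}

\section{Enumeration}\label{sec:count}

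We follow the repeated extraction in \cite[Section~3]{WY}. There the
blocks are counted through their sumsets. Here they lie in a small
family of small sets.

\begin{lemma}\label{lem:containers}
There is a family $\mathcal C$ of $N^{O(1)}$ finite sets of integers with
the following property. If $A\subseteq[N]$ is square-sum-free and has
$k\ge N^{1/4}$ elements, then some member of $\mathcal C$ of size
$O(N/k^2)$ contains at least $ck$ elements of $A$.
\end{lemma}

\begin{proof}
We replace the body of Proposition~\ref{prop:body} by a parallelepiped.
Choose $v_1,\ldots,v_d\in K\cap\Z^d$ maximizing
$D=|\det(v_1,\ldots,v_d)|$. Property (i) and Proposition~\ref{prop:small}
give $1\le D\ll V\ll N/k^2$. The lattice
$\Gamma=\{t\in\R^d:\sum_it_iv_i\in\Z^d\}$ lies in $D^{-1}\Z^d$ and contains
$\Z^d$ with index $D$. By Cramer's rule,
\[
 \psi(K\cap\Z^d)\subseteq
 \Bigl\{\sum_{i=1}^dt_i\psi(v_i):t\in\Gamma\cap[-1,1]^d\Bigr\}.
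\]
The set on the right has at most $3^dD$ elements, and we include it in
$\mathcal C$.

This set is determined by $d$, $\Gamma$ and the integers $\psi(v_i)$, which
are $O(N)$ by (ii). The group $\Gamma/\Z^d$ is generated by $d$ elements
of $D^{-1}\Z^d/\Z^d$. For each $D\ll N$ there are thus at most $D^{d^2}$
choices for $\Gamma$. Hence $|\mathcal C|\le N^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
The subsets of one largest set give $\nu(N)\ge2^{\SF(N)}$, which proves
the lower bound.

For the upper bound we split each set into blocks. By
Theorem~\ref{thm:size}, there is an absolute $C_1$ with
$\SF(N)\le C_1N^{1/3}$. Let $A\subseteq[N]$ be square-sum-free. As long as
the current set has $k\ge N^{1/4}$ elements, remove a block of exactly
$\lceil ck\rceil$ elements lying in a member of $\mathcal C$ of size
$O(N/k^2)$. What remains is square-sum-free, so Lemma~\ref{lem:containers}
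applies at each step. The successive sizes $k_0>k_1>\cdots$ are determined
by $k_0=|A|$ and satisfy
\[
 k_j\le(1-c)^jC_1N^{1/3}.
\]
In particular, there are $O(\log N)$ steps.

We count the possible blocks. The inequality $\binom nb\le(3n/b)^b$ shows
that step $j$ has at most $N^{O(1)}(C_2N/k_j^3)^{k_j}$ outcomes, for an
absolute constant $C_2$. We may assume $C_2\ge27C_1^3$. Then
$x\log(C_2N/x^3)$ is positive and increasing for $0<x\le C_1N^{1/3}$, so
\[
 \sum_jk_j\log\frac{C_2N}{k_j^3}
 \le C_1N^{1/3}\sum_{j\ge0}(1-c)^j
 \left(\log\frac{C_2}{C_1^3}+3j\log\frac1{1-c}\right)\ll N^{1/3}.
\]
The choice of $k_0$ and the factors $N^{O(1)}$ contribute
$\exp(O((\log N)^2))$. The final remainder has fewer than $N^{1/4}$
elements and can be chosen in $\exp(O(N^{1/4}\log N))$ ways. Since $A$ is
the union of its blocks and its remainder, $\log\nu(N)\ll N^{1/3}$.
\end{proof}

\end{document}
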